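\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Si}{Si}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Fisher--Hartwig asymptotics in a trap]{On the Fisher--Hartwig asymptotics for fermions in a trap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the semiclassical asymptotics of all cumulants of order at least three of the number of
particles in a smooth region, for the ground state of noninteracting fermions in a confining
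potential in any dimension. They are given by the Barnes factor of the Fisher--Hartwig formula
if and only if a nonresonance condition holds at the Fermi level. Under this condition we also
express the entanglement entropy, including its area-order term, through the number variance.
This proves a conjecture of Smith, Le Doussal, Majumdar and Schehr for smooth single wells on the
line and for convex or analytic central wells, and extends it to potentials and regions without
symmetry. The proof uses a differential identity, a telescoping sum over length scales, and
Vitali's theorem.
\end{abstract}

\maketitle

\section{Introduction}
Let $H=-h^2\Delta+V(x)$ be a Schr\"odinger operator in $L^2(\R^d)$, $d\ge1$, with a smooth real
potential such that, for some $m>0$,
\[
|\partial^\alpha V(x)|\le C_\alpha(1+|x|)^m,\qquad V(x)\ge C^{-1}|x|^m-C.
\]
Denote its eigenvalues by $E_1\le E_2\le\cdots$ and its orthonormal eigenfunctions by $\psi_j$,
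and write $B_{jk}=\langle\psi_j,B\psi_k\rangle$ for a bounded function or operator $B$.
Fix $\mu$ such that $\nabla V\ne0$ on $\{V=\mu\}$, and a Fermi level $\mu_h=\mu+O(h)$.
Our subject is the behavior as $h\to0$, possibly along a sequence, of the determinant
\begin{equation}\label{D}
D_h(v)=\det\big((e^{v})_{jk}\big)_{E_j,E_k\le\mu_h}.
\end{equation}
If $x_1,x_2,\dots$ are the positions of fermions filling the levels $E_j\le\mu_h$, then
$D_h(v)=\E\exp\sum_iv(x_i)$. For plane waves on a circle, (\ref{D}) would be the Toeplitz
determinant with symbol $e^v$.

Let $\Lambda$ be an open set whose boundary is smooth, compact, and contained in the bulk
$\{V<\mu\}$. Let $\chi$ be its indicator function and $N$ the number of particles in $\Lambda$.
The symbol $e^{z\chi}$ has a jump on $\partial\Lambda$, and
\[
\ln D_h(z\chi)=\ln\E e^{zN}=\sum_{k\ge1}C_k(N)\frac{z^k}{k!}
\]
generates the cumulants of $N$. If $t_i$ are the eigenvalues of the matrix
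$(\chi_{jk})_{E_j,E_k\le\mu_h}$, the R\'enyi entanglement entropy of $\Lambda$ is
\[
S_q=\frac1{1-q}\sum_i\ln\big(t_i^q+(1-t_i)^q\big).
\]
The von Neumann entropy $S_1$, and all formulae below for $q=1$, are defined by continuity. Set
\begin{equation}\label{A}
n=h^{1-d},\qquad
A=\frac{|B^{d-1}|}{(2\pi)^{d-1}}\int_{\partial\Lambda}(\mu-V(x))^{(d-1)/2}dS(x),
\end{equation}
where $|B^{d-1}|$ is the volume of the unit ball in $\R^{d-1}$. If $d=1$, then $n=1$ and $A$ is
the number of points of $\partial\Lambda$.

To measure the coupling between occupied and empty levels close to $\mu_h$, define
\[
\Sigma_h(f,\delta)=\frac1n\sum_{\mu_h-\delta h\le E_k\le\mu_h<E_j\le\mu_h+\delta h}|f_{jk}|^2.
\]
We say that the Fermi level is \emph{nonresonant} if
\begin{equation}\label{NR}
\lim_{\delta\to0}\,\limsup_{h\to0}\,\Sigma_h(\chi,\delta)=0.
\end{equation}

In Toeplitz and Wiener--Hopf determinants, a jump produces the Fisher--Hartwig factor
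$G(1+\beta)G(1-\beta)$, where $\beta=z/2\pi i$ and $G$ is Barnes' function (see \cite{BW,DIK}).
The same factor occurs for $d=1$, $V=x^2$, when (\ref{D}) reduces to a Hankel determinant
\cite{IK,Ch}. Guided by such solvable cases, Smith, Le Doussal, Majumdar and Schehr \cite{SLMS}
conjectured that this factor determines the higher cumulants and the subleading term of the
entropy for a general smooth potential on the line, and for a central potential when $\Lambda$ is
a ball. For general $V$, the asymptotic formulae known to us stop at the order $n\ln(1/h)$.
Deleporte and Lambert \cite{DL2} found the leading term of $\Var N$ and bounds for the entropy.
Ma and Zheng \cite{MZ} recently extended to Schr\"odinger operators the Widom formula, proved in
the translation invariant case by Sobolev \cite{S} (see \cite{LSS} for the entropy). The higher
cumulants vanish at that order. The conjecture concerns the next order, $n$.

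Our main result is

\begin{theorem}\label{main}
With $\gamma_E$ denoting Euler's constant, let
\[
\cG(z)=\ln\Big[G\Big(1+\frac z{2\pi i}\Big)G\Big(1-\frac z{2\pi i}\Big)\Big]
-(1+\gamma_E)\frac{z^2}{4\pi^2}.
\]
The following statements are equivalent.
\begin{enumerate}
\item[(a)] The condition (\ref{NR}) holds.
\item[(b)] Uniformly on compact subsets of the strip $|\Im z|<\pi$,
\begin{equation}\label{asD}
\ln D_h(z\chi)=z\,\E N+\frac{z^2}2\Var N+n\big(A\,\cG(z)+o(1)\big).
\end{equation}
\item[(c)] For every $k\ge2$,
\begin{equation}\label{asC}
C_{2k-1}(N)=o(n),\qquad
C_{2k}(N)=n\Big((-1)^{k+1}A\,\frac{(2k)!\,\zeta(2k-1)}{k(2\pi)^{2k}}+o(1)\Big).
\end{equation}
\end{enumerate}
Whether or not they hold, $C_k(N)=O(n)$ for every $k\ge3$.
\end{theorem}

For the entropy we obtain

\begin{theorem}\label{entropy}
Let $q>1/2$ and assume (\ref{NR}). Then
\begin{equation}\label{asS}
S_q=\frac{\pi^2}6\Big(1+\frac1q\Big)\Var N+n\big(A\,c_q+o(1)\big),
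\end{equation}
where
\begin{gather*}
c_q=-\frac1{2\pi^2}\int_{\R}F_q(s)\Big[\Re\frac{\Gamma'}{\Gamma}\Big(\frac12+\frac{is}{2\pi}\Big)
+1+\gamma_E\Big]ds,\\
F_q(s)=\frac{\ln(1+e^{qs})-q\ln(1+e^s)}{1-q}.
\end{gather*}
Without (\ref{NR}), the formula (\ref{asS}) holds with its last term replaced by $O(n)$.
\end{theorem}

The hypothesis can be checked from the classical motion. Let $\mathfrak m$ be the Liouville
measure on the energy surface $|\xi|^2+V(x)=\mu$.

\begin{proposition}\label{cases}
The condition (\ref{NR}) holds in each of the following cases.
\begin{enumerate}
\item[(i)] The periodic points of the Hamiltonian flow have $\mathfrak m$-measure zero.
\item[(ii)] $d=1$ and $\{V\le\mu\}$ is an interval.
\item[(iii)] $V$ is a positive definite quadratic form.
\item[(iv)] $d\ge2$, $V$ and $\Lambda$ are rotation invariant, and
$\{r>0:r^2(\mu-V(r))\ge L^2\}$ is an interval or empty for each $L>0$. This includes all convex
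central potentials.
\item[(v)] $d\ge2$, $V$ and $\Lambda$ are rotation invariant, $V$ is real analytic, and
$\{V\le\mu\}$ is connected.
\end{enumerate}
\end{proposition}

\begin{remark}
For a central potential and a ball of radius $r$, we have $An=2(k_Fr)^{d-1}/\Gamma(d)$ with
$k_F=h^{-1}\sqrt{\mu-V(r)}$. For an interval, $An=2$. In these cases (\ref{asC}) and (\ref{asS})
are the formulae conjectured in \cite{SLMS}. That paper takes $h=1$ and $\mu\to\infty$. We use the
semiclassical formulation of \cite{DL2}, which is the same limit after a dilation when $V$ is
homogeneous. No symmetry of $V$ or $\Lambda$ is needed in (i)--(iii).
\end{remark}

\begin{remark}
Resonances do occur. Let $d=1$, let $V$ be an even double well with the barrier above $\mu$, and
let $\Lambda$ be an interval inside the right well. The eigenvalues near $\mu$ form exponentially
close pairs, whose eigenfunctions agree in the right well up to a sign and an error $o(1)$
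\cite{HR}. If $\mu_h$ separates such a pair $E_k,E_j$, then $|\chi_{jk}|$ tends to half the
fraction of the classical period spent in $\Lambda$. Hence (\ref{NR}) fails, and so does
(\ref{asC}) for some $k$.
\end{remark}

\begin{remark}
As in the conjecture, the variance is left unexpanded. We do not treat $q\le1/2$. For a
nonanalytic central potential covered by neither (i) nor (iv), Theorem \ref{main} reduces the
conjecture on the cumulants to (\ref{NR}), which we have not decided in that case.
\end{remark}

The plan of the proof is taken from the work of Deift, Its and Krasovsky \cite{DIK} on Toeplitz
determinants. They deform the symbol continuously and integrate differential identities, which
gives the answer in a restricted range of parameters. A telescoping representation then yields a
uniform bound in the whole range, and Vitali's theorem carries the answer over. For two jumps
$\pm\beta$, their full range is our strip $|\Im z|<\pi$.

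Their asymptotic analysis rests on a Riemann--Hilbert problem, which is not available here. We
deform the symbol by removing its length scales one after another. Section \ref{proj} contains
estimates for the spectral projection, and Section \ref{diff} the differential identities. In
Section \ref{fact} we replace the Riemann--Hilbert problem by an approximate factorization of the
symbol into operators which raise and lower the energy. In Section \ref{integ} we use it to show
that, for real $z$, the scales much larger than $h$ affect only the mean and the variance. What
is left lives in a layer of width $O(h)$ and reduces to the sine kernel. A telescoping sum over
the scales then gives the uniform bound needed for complex $z$ and for the entropy.
Proposition \ref{cases} is proved in the Appendix.

The separation of a singularity from the rest of a symbol goes back to Basor \cite{B}. Our
factorization is modelled on the Wiener--Hopf proof of Szeg\H o's theorem \cite{W}. For smooth
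symbols, strong Szeg\H o theorems for spectral projections were obtained in \cite{GO,LRS,DL1}.
Commutator bounds related to Lemma \ref{comm} appear in \cite{LS,FM,DL2}, and the contour
integral for the entropy is a form of the one used by Jin and Korepin \cite{JK}.

\section{Spectral projection}\label{proj}
In this section we estimate commutators with the projection $P=\one(H\le\mu_h)$. We write
$P^\perp=1-P$, and $\|\cdot\|$, $\|\cdot\|_1$, $\|\cdot\|_2$ for the operator, trace and
Hilbert--Schmidt norms. Throughout, $h$ is small, and the positive constants $C,c$ do not depend
on $h$ or on the length scales, unless indicated.

Choose $r_0\in(0,1)$ so that $V<\mu$, and the signed distance to $\partial\Lambda$ (positive in
$\Lambda$) is smooth, on the closed $2r_0$-neighborhood of $\partial\Lambda$. Let $\rho$ be a
smooth function, locally constant outside a compact set, which equals the signed distance in this
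neighborhood. Elsewhere we require that it has the same sign and that $|\rho|>2r_0$. Let
$\one_\ep$ be the indicator of the layer $\{|\rho|\le\ep\}$, whose volume is $O(\ep)$ for
$\ep\le r_0$.

We use three standard facts. Here $\Psi$ is the class of semiclassical pseudodifferential
operators whose symbols are bounded with all derivatives, uniformly in $h$.
\begin{enumerate}
\item[(F1)] Operators in $\Psi$ are uniformly bounded, and $[\Psi,\Psi]\subset h\Psi$. If $g$ is
real, smooth, and constant near $+\infty$, then $g(H)\in\Psi$. Conjugation by $e^{itg(H)/h}$
preserves $\Psi$, uniformly for bounded $t$ (Egorov's theorem). See \cite[Chs.~7, 8]{DS},
\cite[Ch.~IV]{R}.
\item[(F2)] If $B\in\Psi$ has principal symbol $b$ and $\lambda\ge1$ is fixed, then
\[
\limsup_{h\to0}\frac1n\sum_{|E_j-\mu|\le\lambda h}\|B\psi_j\|^2\le C\lambda\int|b|^2d\mathfrak m.
\]
This is a consequence of the trace formula for small times \cite{HMR}, \cite[Ch.~10]{DS}.
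\item[(F3)] We have $\sum_{|E_j-E|\le h}|\psi_j(x)|^2\le Cn$, uniformly for $|\rho(x)|\le2r_0$ and
$E$ in a fixed small neighborhood of $\mu$. This is the $L^\infty$ bound for quasimodes
\cite{KTZ}.
\end{enumerate}

Dilate a ball of radius $h$, centered in a fixed compact set, to the unit ball. All powers of $H$
are bounded on the range of $\one(H\le\mu+2)$. By interior elliptic estimates, this projection
becomes a uniformly bounded map from $L^2$ to each Sobolev space $H^k$ of the unit ball. The
embedding of $H^k$ into $L^2$ is trace class for $k>d$, and the layer of width $\ep\ge h$ is
covered by $O(\ep h^{-d})$ balls of radius $h$. Therefore, for $|\rho(x)|\le2r_0$ and
$h\le\ep\le r_0$,
\begin{equation}\label{ell}
\sum_{E_j\le\mu+2}|(h\partial)^\alpha\psi_j(x)|^2\le C_\alpha h^{-d},\qquad
\|\one_\ep(h\partial)^\alpha P\|_1\le C_\alpha\ep h^{-d}.
\end{equation}
The same estimates give
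$|(h\partial)^\alpha\psi_j(x)|^2\le C_\alpha h^{-d}\int_{|y-x|<h}|\psi_j|^2dy$ for
$E_j\le\mu+2$. Using (F3) when $\lambda h$ is small and (\ref{ell}) otherwise, we find
\begin{equation}\label{HS}
\big\|\one_\ep(h\partial)^\alpha\,\one(|H-\mu_h|\le\lambda h,\ H\le\mu_h+1)\big\|_2^2
\le C_\alpha\ep\lambda n,\qquad \lambda\ge1,\quad\ep\le r_0.
\end{equation}

\begin{lemma}\label{comm}
Let $F$ be real, smooth and supported in $[-1,1]$. Let $h\le\ep'\le\ep\le r_0$ and
$u=F(\rho/\ep)$. Then
\begin{equation}\label{c1}
\|[P,u]\|_1\le Cn,\qquad \|\one_{\ep'}[P,u]\|_1\le Cn(\ep'/\ep)^{1/2},
\end{equation}
where $C$ depends on $F$ only through its $C^4$ norm. If only $F'$ is supported in $[-1,1]$, then
(\ref{c1}) holds for fixed $\ep$, with $C$ depending on $\ep$.
\end{lemma}

\begin{proof}
Let $I_0=[0,h/\ep]$ and $I_j=(2^{j-1}h/\ep,2^jh/\ep]$, $j\ge1$. Put
\[
P_j^-=\one(\mu_h-H\in I_j),\quad P_j^+=\one(H-\mu_h\in I_j\cap(0,1]),\quad
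P^\infty=\one(H>\mu_h+1).
\]
The commutator $[P,u]=PuP^\perp-P^\perp uP$ is a signed sum of the blocks $P_j^\pm uP_k^\mp$,
$P^\infty uP$ and $PuP^\infty$.

Suppose that $X$ maps a spectral subspace of $H$ to one lying higher by at least $\gamma>0$. Then
$X=\int_0^\infty e^{-tH}[H,X]e^{tH}dt$. Applying this twice gives
$\|X\|_p\le\gamma^{-2}\|[H,[H,X]]\|_p$, $p=1,2$, and the same bound holds for $X^*$. By direct
computation,
\[
[H,[H,u]]=(h/\ep)^2\sum_{|\alpha|\le2}b_\alpha(x)(h\partial)^\alpha,\qquad
|b_\alpha|\le C\one_\ep .
\]
For $l=\max(j,k)\ge1$ we can take $\gamma=2^{l-1}h/\ep$, and (\ref{HS}) yields
\begin{equation}\label{blocks}
\|P_j^\pm uP_k^\mp\|_1\le C4^{-l}2^{(j+k)/2}n,\qquad
\|P_j^\pm uP_k^\mp\|_2\le C4^{-l}(2^kn)^{1/2}.
\end{equation}
For $j=k=0$, (\ref{blocks}) follows from (\ref{HS}) and $u=\one_\ep u\one_\ep$. In the last case
of the lemma it follows instead from (F2), which bounds the rank of $P_0^\pm$ by $C_\ep n$.

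Since $\|\one_{\ep'}P_j^\pm\|_2^2\le C2^jn\ep'/\ep$, we also have
\[
\|\one_{\ep'}P_j^\pm uP_k^\mp\|_1\le C4^{-l}2^{(j+k)/2}n(\ep'/\ep)^{1/2}.
\]
These bounds are summable over $j,k$. Finally, by (\ref{ell}),
$\|P^\infty uP\|_1\le C(h/\ep)^2\ep h^{-d}\le Cn\ep'/\ep$.
\end{proof}

Fix two smooth functions $\omega,\tau:\R\to[0,1]$. The function $\omega$ is supported in $[-1,1]$
and equals $1$ on $[-\frac12,\frac12]$. The function $\tau$ is nondecreasing and equals $0$,
$\frac12$, $1$ on $(-\infty,-1]$, $[-\frac12,\frac12]$, $[1,\infty)$, respectively. Thus
\[
a_\ep=\tau(\rho/\ep)
\]
is a smoothing of $\chi$ on the scale $\ep$. Taking $F=\omega$ in (\ref{c1}), we obtain
\begin{equation}\label{far}
\|\one_{\ep'}P(1-\one_\ep)\|_1\le Cn(\ep'/\ep)^{1/2},\qquad h\le\ep'\le\ep/2,\quad\ep\le r_0.
\end{equation}
Next, write $a_\ep-a_{r_0}$ and $a_h-a_\ep$ as sums of differences of the functions $a$ with
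scale ratio at most $2$. Apply the lemma to these differences and to $a_{r_0}$, and apply
(\ref{ell}) to $\chi-a_h$. This gives
\begin{equation}\label{log}
\|[P,a_\ep]\|_1\le Cn\ln\frac2\ep,\qquad \|[P,\chi-a_\ep]\|_1\le Cn\ln\frac{2\ep}h,\qquad
h\le\ep\le r_0.
\end{equation}

\section{Differential identities}\label{diff}
The formulae of this section are exact. Determinants and inverses of operators $PBP$ are taken on
the range of $P$, so that $D_h(v)=\det Pe^vP$. Define
\begin{equation}\label{Rdef}
R(v)=\ln D_h(v)-\Tr Pv-\tfrac12\Tr PvP^\perp v.
\end{equation}
Since $\E N=\Tr P\chi$ and $\Var N=\Tr P\chi P^\perp\chi$, the formula (\ref{asD}) states that
$R(z\chi)/n\to A\cG(z)$. For real bounded $v$, introduce the oblique projection
\[
\Pi_v=P(Pe^vP)^{-1}Pe^v,\qquad \Pi_vP=P.
\]

\begin{proposition}\label{id}
Let $v=v_t$ be a differentiable family of real bounded functions, and $u=\partial v/\partial t$.
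Then
\begin{equation}\label{id1}
\frac\partial{\partial t}R(v)=\Tr\,(\Pi_v-v)P^\perp uP.
\end{equation}
\end{proposition}

\begin{proof}
By Jacobi's formula, $\partial_t\ln D_h(v)=\Tr\Pi_vuP=\Tr Pu+\Tr\Pi_vP^\perp uP$. The form
$\Tr PvP^\perp u=\Tr Pvu-\Tr PvPu$ is symmetric. Hence the derivative of
$\frac12\Tr PvP^\perp v$ is $\Tr vP^\perp uP$.
\end{proof}

A second deformation provides a bound for complex symbols.

\begin{proposition}\label{apriori}
Let $0\le f\le1$ and $z=x+iy$, $|y|<\pi$. Then $D_h(zf)\ne0$. With the branch of the logarithm
vanishing at $z=0$,
\begin{equation}\label{ap}
|R(zf)|\le\Big(\frac{|z|e^{|x|/2}}{\cos(y/2)}+|z|^2\Big)\|[P,f]\|_1.
\end{equation}
\end{proposition}

\begin{proof}
Let $f^o=PfP^\perp+P^\perp fP$ and $f_t=f-(1-t)f^o$, $0\le t\le1$. The operator $f_t$ is a convex
combination of $f$ and $PfP+P^\perp fP^\perp$, so $0\le f_t\le1$. Write the polar decomposition
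$e^{xf_t/2}P=JW$, where $J$ is an isometry and $W>0$ on the range of $P$. Then
$Pe^{zf_t}P=WJ^*e^{iyf_t}JW$. The real part of $e^{-iy/2}J^*e^{iyf_t}J$ is at least $\cos(y/2)$.
Therefore $Pe^{zf_t}P$ is invertible, and
\[
B=e^{xf_t/2}P(Pe^{zf_t}P)^{-1}Pe^{xf_t/2}=J(J^*e^{iyf_t}J)^{-1}J^*
\]
has norm at most $1/\cos(y/2)$. By Duhamel's formula,
\[
\frac\partial{\partial t}\ln\det Pe^{zf_t}P
=z\int_0^1\Tr\big(e^{((1-s)z-x/2)f_t}Be^{(sz-x/2)f_t}f^o\big)ds.
\]
The product of the norms of the two exponentials is at most $e^{|x|/2}$, and
$\|f^o\|_1=\|[P,f]\|_1$. At $t=0$ the logarithm equals $z\Tr Pf$. Integrating over $t$ and using
$0\le\Tr PfP^\perp f\le\|[P,f]\|_1$, we obtain (\ref{ap}).
\end{proof}

\section{Asymptotics for the factorization problem}\label{fact}
If $e^v=e^{w^*}e^w$, where $w$ preserves the range of $P$, then $\Pi_v=e^{-w}Pe^w$. If, moreover,
$v=w+w^*$ and $w$ commutes with $u$, the right-hand side of (\ref{id1}) vanishes. We first show
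that it is enough to have these properties approximately, and only in the region where
$P^\perp uP$ is concentrated. We then construct $w$.

\begin{lemma}\label{stab}
Let $v,\tilde v,u$ be real functions with $|v|,|\tilde v|\le b$ and $|u|\le C$. Let
$\theta_1,\theta_2$ be functions with values in $[0,1]$, and $w$ a bounded operator, such that
\[
(1-\theta_2)\theta_1=0,\qquad (v-\tilde v)\theta_2=0,\qquad w+w^*=\tilde v.
\]
Set $Z=P^\perp uP$ and
\[
K=\|[P,u]\|_1+\|[P,\tilde v]\|_1,\qquad \kappa=\|P^\perp wP\|_2,\qquad
\eta=\max_{f\in\{\tilde v,u,\theta_1,\theta_2\}}\|[w,f]\|.
\]
Then
\begin{equation}\label{st}
|\Tr(\Pi_v-v)Z|\le Ce^{Cb}\big(\|(1-\theta_1)Z\|_1+\|(1-\theta_2)P\theta_1\|_1
+\eta K+\kappa K^{1/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
Call a quantity negligible if it is bounded by the right-hand side of (\ref{st}), and write
$\approx$ for equality up to such quantities. The operators $Z$ and $Y=P\tilde vP^\perp$ have
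trace norm at most $K$, and Hilbert--Schmidt norm at most $C(1+b)^{1/2}K^{1/2}$.

Let $|s|\le1$. As $\Re w=\tilde v/2$, we have $\|e^{sw}\|\le e^{|s|b/2}$. Hence
$\|[e^{sw},B]\|\le e^{b/2}\|[w,B]\|$ for bounded $B$, and similarly for $w^*$. The operator
$X(s)=P^\perp e^{sw}P$ solves
\[
X'=(P^\perp wP^\perp)X+(P^\perp wP)e^{sw}P,\qquad X(0)=0,
\]
and $\|\Re P^\perp wP^\perp\|\le b/2$. Furthermore, the derivative of
$e^{(1-s)\tilde v}e^{sw^*}e^{sw}$ is $e^{(1-s)\tilde v}[e^{sw^*},w]e^{sw}$, and
$[w^*,w]=[\tilde v,w]$. These two observations give
\begin{equation}\label{two}
\|P^\perp e^{sw}P\|_2\le e^{b}\kappa,\qquad \|e^{\tilde v}-e^{w^*}e^w\|\le e^{2b}\eta.
\end{equation}

Put $\Pi'=e^{-w}Pe^w$. Since $(1-\Pi_v)P=0$,
\begin{align*}
\Pi_v-\Pi'&=\Pi_v(1-\Pi')-(1-\Pi_v)\Pi'\\
&=P(Pe^vP)^{-1}P\,e^ve^{-w}P^\perp e^w-(1-\Pi_v)P^\perp e^{-w}Pe^w.
\end{align*}
Multiply by $Z$ and take the trace. The last term is negligible by (\ref{two}). In the other term
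substitute
\[
e^v=e^{w^*}e^w+(e^{\tilde v}-e^{w^*}e^w)+(e^v-e^{\tilde v})(1-\theta_2)
\]
for the factor $e^v$ adjacent to $e^{-w}$. The first summand produces
$Pe^{w^*}P^\perp=(P^\perp e^wP)^*$, so the first two contributions are negligible by (\ref{two}).
The third is at most $Ce^{Cb}\|(1-\theta_2)e^{-w}P^\perp e^wZ\|_1$. With negligible errors we may
replace $Z$ here by $\theta_1Z$, and then commute $\theta_1$ with $e^w$ and $\theta_2$ with
$e^{-w}$. The result contains the factor $(1-\theta_2)P^\perp\theta_1=-(1-\theta_2)P\theta_1$ and
is negligible. Thus $\Tr\Pi_vZ\approx\Tr\Pi'Z$.

Now $\Tr PZ=0$ and $[P,w]=Y-P^\perp wP-(P^\perp wP)^*$. Consequently,
\[
\Tr\Pi'Z=\int_0^1\Tr\big(e^{-sw}[P,w]e^{sw}Z\big)ds
\approx\int_0^1\Tr\big(Y\,P^\perp e^{sw}P^\perp uPe^{-sw}P\big)ds.
\]
By (\ref{two}), the two projections adjacent to $u$ can be omitted. Since
$\|e^{sw}ue^{-sw}-u\|\le e^b\eta$, we arrive at $\Tr\Pi'Z\approx\Tr Yu=\Tr\tilde vZ$. Finally,
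$\Tr(v-\tilde v)Z=\Tr(v-\tilde v)(1-\theta_1)Z\approx0$.
\end{proof}

We construct $w$ by a truncated Hilbert transform in time. Fix a smooth nondecreasing function
$g$, constant near $+\infty$, with $g(E)=E$ for $E\le\mu+1$. For a real bounded function $f$ and
$T>0$, set
\begin{equation}\label{w}
f(t)=e^{itg(H)/h}fe^{-itg(H)/h},\qquad
w_T(f)=\frac f2+\frac i{2\pi}\int_0^T\frac{f(t)-f(-t)}t\,dt.
\end{equation}
The integral converges in norm because $g(H)$ is bounded. Clearly $w_T(f)+w_T(f)^*=f$, and
\begin{equation}\label{wjk}
w_T(f)_{jk}=\Big(\frac12-\frac{\Si(T\nu_{jk})}\pi\Big)f_{jk},\qquad
\nu_{jk}=\frac{g(E_j)-g(E_k)}h,
\end{equation}
where $\Si(s)=\int_0^s t^{-1}\sin t\,dt=\frac\pi2\sgn s+O((1+|s|)^{-1})$.

We say that $f$ is \emph{of scale $r$} if $f=F(\rho)$, with $F$ real and smooth and
$|F^{(k)}(s)|\le C(r+|s|)^{-k}$ for $k=0,1,2$.

\begin{lemma}\label{wl}
Let $f$ and $\tilde f$ be of scales $r$ and $\tilde r$. Let $T\le T_0$ and $0<\lambda\le1/(2h)$.
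Then
\begin{gather}
\|[w_T(f),\tilde f]\|\le C_{T_0}\frac{hT}{r\tilde r},\label{w1}\\
\|P^\perp w_T(f)P\|_2^2\le Cn\,\Sigma_h(f,\lambda)+C(\lambda T)^{-2}\|[P,f]\|_1.\label{w2}
\end{gather}
\end{lemma}

\begin{proof}
By (F1), $\partial_t\rho(t)\in\Psi$ uniformly for $|t|\le T_0$. Hence
$\|[\rho(t),\rho]\|\le C_{T_0}h|t|$. Let $f=F(\rho)$ and write
$F'(s)=\int\phi(p)e^{ips}dp$. Then
\[
\int|\phi|\,dp\le C\|F'\|_{L^2}^{1/2}\|F''\|_{L^2}^{1/2}\le C/r.
\]
For bounded self-adjoint $X$ we have $F(X)=F(0)+\int\phi(p)(e^{ipX}-1)\,dp/(ip)$, and therefore
$\|[F(X),B]\|\le Cr^{-1}\|[X,B]\|$. Applying this to both functions gives
$\|[f(t),\tilde f]\|\le C_{T_0}h|t|/(r\tilde r)$, which implies (\ref{w1}).

To prove (\ref{w2}), sum the squared moduli of (\ref{wjk}) over $E_k\le\mu_h<E_j$. If a pair does
not occur in $\Sigma_h(f,\lambda)$, then $\nu_{jk}\ge\lambda$, and the bracket in (\ref{wjk}) is
$O(1/\lambda T)$. It remains to use $\|P^\perp fP\|_2^2\le C\|[P,f]\|_1$.
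\end{proof}

\section{Integration of the differential identity.
Proof of Theorems \ref{main} and \ref{entropy}}\label{integ}

\subsection{Intermediate scales. The case of real $z$.}\label{mid}
Let $Q_0$ be a large constant, and consider the family
\begin{equation}\label{fQ}
f_Q=\chi-a_{hQ}+a_{1/Q},\qquad Q_0\le Q\le h^{-1/2}.
\end{equation}
It is obtained from $\chi$ by removing the scales between $hQ$ and $1/Q$, and $f_Q=\chi$ for
$Q=h^{-1/2}$. The monotonicity of $\tau$ and (\ref{log}) give
\begin{equation}\label{fQb}
0\le f_Q\le1,\qquad \|[P,f_Q]\|_1\le Cn\ln Q.
\end{equation}
The following estimate does not require (\ref{NR}).

\begin{proposition}\label{midp}
For real $z$ and $Q_0\le Q\le h^{-1/2}$,
\begin{equation}\label{dQ}
\Big|Q\frac\partial{\partial Q}R(zf_Q)\Big|\le Ce^{C|z|}nQ^{-1/25}.
\end{equation}
\end{proposition}

\begin{proof}
We have $Q\partial_Qf_Q=F(\rho/hQ)+F(Q\rho)$ with $F(s)=s\tau'(s)$. By (\ref{id1}), it suffices to
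estimate the left-hand side of (\ref{st}) for
\[
v=zf_Q,\qquad u=F(\rho/\ep),\qquad hQ\le\ep\le1/Q.
\]
The function $u$ is supported in $\ep/2\le|\rho|\le\ep$. Let $M=Q^{1/12}$ and
\[
\theta_k=\omega\big(\rho/(\ep M^k)\big)-\omega\big(\rho M^k/\ep\big),\qquad k=1,2,3.
\]
Then $\theta_k=1$ for $\ep M^{-k}\le|\rho|\le\ep M^k/2$, and $\theta_k$ is supported in
$\ep M^{-k}/2\le|\rho|\le\ep M^k$. If $Q_0$ is large, then $M\ge4$ and all these lengths lie in
$[h,r_0]$. Choose
\[
\tilde v=z\theta_3f_Q,\qquad w=z\,w_T(\theta_3f_Q),\qquad T=\ep M^5,\qquad
\lambda=(\ep M^4)^{-1}.
\]
Then $T\le1$, $1\le\lambda\le1/(2h)$, and the hypotheses of Lemma \ref{stab} hold. We estimate
the quantities in (\ref{st}) in turn.

Since $(1-\theta_1)u=0$, we have $(1-\theta_1)Z=-(1-\theta_1)PuP$. By (\ref{far}) and its adjoint,
\[
\|(1-\theta_1)Z\|_1+\|(1-\theta_2)P\theta_1\|_1\le CnM^{-1/2}.
\]
By (\ref{c1}), (\ref{fQb}) and the Leibniz rule, $K\le C(1+|z|)n\ln Q$.

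For $\rho\ne0$, the $k$-th derivative of $f_Q$ with respect to $\rho$ is $O(|\rho|^{-k})$. Hence
$\theta_3f_Q$, as well as $u,\theta_1,\theta_2$, is of scale $\ep M^{-3}$. By (\ref{w1}),
\[
\eta\le C(1+z^2)hM^{11}/\ep\le C(1+z^2)/M.
\]
Finally, (\ref{HS}) gives $\Sigma_h(\theta_3f_Q,\lambda)\le C\ep M^3\lambda=C/M$. As
$\lambda T=M$, we obtain from (\ref{w2})
\[
\kappa^2\le Cz^2n(M^{-1}+M^{-2}\ln Q)\le Cz^2n/M.
\]
The right-hand side of (\ref{st}) is therefore at most $Ce^{C|z|}nQ^{-1/24}\ln Q$, and (\ref{dQ})
follows.
\end{proof}

Integration up to $h^{-1/2}$ gives, for real $z$,
\begin{equation}\label{step1}
|R(z\chi)-R(zf_Q)|\le Ce^{C|z|}nQ^{-1/25}.
\end{equation}

\subsection{Removing the macroscopic scale.}\label{macro}
Assume (\ref{NR}), and fix $Q\ge Q_0$ and a real $z$. We apply (\ref{id1}) to the family
\[
v=z(\chi-a_{hQ})+tzu,\qquad u=a_{1/Q},\qquad 0\le t\le1.
\]
Fix $T>0$ and $0<\delta\le1$. In Lemma \ref{stab} take
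\[
\tilde v=tzu,\quad w=tz\,w_T(u),\quad \theta_1=1-\omega(\rho/h^{1/3}),\quad
\theta_2=1-\omega(\rho/h^{2/3}).
\]
The hypotheses hold for small $h$, and the following estimates are uniform in $t$. By the last
part of Lemma \ref{comm} and by (\ref{far}), the first two terms in (\ref{st}) are $O(nh^{1/6})$.
By (\ref{w1}), $\eta=O(h^{1/3})$. The constants in these two statements may depend on $z,Q,T$.

By (\ref{log}), $K\le C_zn\ln Q$. Since $|\chi-u|\le\one_{1/Q}$, the bound (\ref{HS}) with
$\lambda=1$ gives $\Sigma_h(u,\delta)\le2\Sigma_h(\chi,\delta)+C/Q$. So by (\ref{w2}),
\[
\kappa^2\le C_zn\big(\Sigma_h(\chi,\delta)+Q^{-1}+(\delta T)^{-2}\ln Q\big).
\]
Integrate over $t$, and let $h\to0$, $T\to\infty$, $\delta\to0$, in this order. By (\ref{NR}),
\begin{equation}\label{step2}
\limsup_{h\to0}\frac1n\big|R(zf_Q)-R(z(\chi-a_{hQ}))\big|\le C_z\Big(\frac{\ln Q}Q\Big)^{1/2}.
\end{equation}

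\subsection{The microscopic scale.}\label{micro}
Keep $Q$ and $z\in\R$ fixed. We have $z(\chi-a_{hQ})=\Phi(\rho/hQ)$, where
\[
\Phi(s)=z\big(\one(s>0)-\tau(s)\big)
\]
has compact support and is smooth except for a jump of size $z$ at $0$. Let $\mathsf S_p$ be the
projection in $L^2(\R)$ with kernel $\sin p(s-s')/\pi(s-s')$. For a function $X(p)$, write
\[
\langle X\rangle=(2\pi)^{1-d}\int_{\partial\Lambda}dS(x)\int_{|\xi'|^2<\mu-V(x)}
X\big(\sqrt{\mu-V(x)-|\xi'|^2}\big)\,d\xi',\qquad\xi'\in\R^{d-1}.
\]
For $d=1$ there is no variable $\xi'$. Note that $\langle1\rangle=A$.

\begin{lemma}\label{blow}
Let $F_1,\dots,F_k$ be bounded, compactly supported, and continuous away from $0$. Then
\[
\frac1n\Tr\big(F_1(\rho/h)P\cdots F_k(\rho/h)P\big)\to
\big\langle\Tr(F_1\mathsf S_p\cdots F_k\mathsf S_p)\big\rangle.
\]
\end{lemma}

\begin{proof}
Fix $x_0\in\partial\Lambda$ with inner normal $\mathbf e$, and put $x=x_0+hy$. The operator
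$H-\mu_h$ becomes $-\Delta+V(x_0+hy)-\mu_h$. It converges to $-\Delta+V(x_0)-\mu$ on the core
$C_c^\infty$, hence in the strong resolvent sense. Zero is not an eigenvalue of the limit.
Therefore the rescaled projection $P_h$ converges strongly to the Fourier projection $P_0$ onto
$|\xi|^2\le\mu-V(x_0)$. The multiplication operators $F_i(\rho/h)$ converge strongly to
$F_i(y\cdot\mathbf e)$.

By (\ref{ell}), the kernels $P_h(y,y')$ are locally bounded together with their derivatives, so
they converge locally uniformly. Since $\|P_h(\cdot,y)\|^2=P_h(y,y)$, it follows that
$P_h(\cdot,y)\to P_0(\cdot,y)$ in $L^2$. Hence the diagonal of the kernel of
$P_hF_2P_h\cdots F_kP_h$ converges pointwise to that of $P_0F_2P_0\cdots F_kP_0$. It is bounded by
$CP_h(y,y)$, uniformly in $x_0$.

Now compute the trace in the coordinates $x=x_0+hs\mathbf e$, where $dx=h(1+O(h))\,ds\,dS(x_0)$,
and use dominated convergence. The Fourier transform in the variables orthogonal to $\mathbf e$
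decomposes $P_0$ into the projections $\mathsf S_p$ with $p^2=\mu-V(x_0)-|\xi'|^2$. This gives the
stated limit.
\end{proof}

For $v=\Phi(\rho/hQ)$, the last two terms of (\ref{Rdef}) are combinations of such traces. Also
$\ln D_h(v)=\Tr\ln(1+B)$, where $B=P(e^v-1)P$ has spectrum in a fixed compact subset of
$(-1,\infty)$, and $\|B\|_1\le C_{z,Q}n$ by (\ref{ell}). The corresponding operators with
$\mathsf S_p$ in place of $P$ have trace norm $O(p)$. Approximating $t^{-1}\ln(1+t)$ uniformly by
polynomials, we obtain from the lemma
\begin{equation}\label{step3}
\frac1nR(z(\chi-a_{hQ}))\to\langle\mathcal R(2pQ)\rangle.
\end{equation}
Here $\mathcal R(2pQ)$ is the expression (\ref{Rdef}) for the projection $\mathsf S_p$ and the
function $\Phi(\cdot/Q)$. After a Fourier transform and a dilation it takes the form
\[
\mathcal R(\alpha)=\ln\det W_\alpha(e^\Phi)-\alpha\check\Phi(0)
-\int_0^\infty\min(x,\alpha)|\check\Phi(x)|^2dx,
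\]
where $\check\Phi(x)=\frac1{2\pi}\int\Phi(s)e^{ixs}ds$ and $W_\alpha$ denotes the Wiener--Hopf
operator on an interval of length $\alpha$.

We apply the theorem of Basor and Widom \cite{BW}. For a real, compactly supported, piecewise
smooth $\Phi$ with a single jump $z=2\pi\ell$, it states that, as $\alpha\to\infty$,
\begin{gather*}
\ln\det W_\alpha(e^\Phi)=\alpha\check\Phi(0)+\ell^2\ln\alpha+I+\ln[G(1+i\ell)G(1-i\ell)]+o(1),\\
I=\int_0^\infty\Big(x|\check\Phi(x)|^2-\ell^2\,\frac{1-e^{-x}}x\Big)dx.
\end{gather*}
On the other hand, $|\check\Phi(x)|^2=\ell^2x^{-2}+O(x^{-3})$, so
\[
\int_0^\infty\min(x,\alpha)|\check\Phi(x)|^2dx=I+\ell^2(\ln\alpha+\gamma_E+1)+o(1).
\]
Thus $\mathcal R(\alpha)\to\cG(z)$. Since $\mathcal R(\alpha)=O(\alpha)$, the function
$\mathcal R$ is bounded on $(0,\infty)$, and the right-hand side of (\ref{step3}) tends to
$A\cG(z)$ as $Q\to\infty$. Combining (\ref{step1}), (\ref{step2}) and (\ref{step3}), we conclude
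that (\ref{NR}) implies (\ref{asD}) for every real $z$.

\subsection{Extension to $|\Im z|<\pi$.}\label{vit}
We claim that for all $y_0<\pi$ and $\sigma>1/2$, without assuming (\ref{NR}),
\begin{equation}\label{unif}
|R(z\chi)|\le C_{\sigma,y_0}\,n\,e^{\sigma|\Re z|},\qquad|\Im z|\le y_0.
\end{equation}
Proposition \ref{apriori} gives this only with an extra factor $\ln(1/h)$. To remove it, set
$Q_k=\min(2^kQ_0,h^{-1/2})$ and write the telescoping sum
\[
R(z\chi)=R(zf_{Q_0})+\sum_{k:\,Q_k<h^{-1/2}}\Delta_k(z),\qquad
\Delta_k(z)=R(zf_{Q_{k+1}})-R(zf_{Q_k}).
\]
Fix $y_1\in(y_0,\pi)$. By (\ref{ap}) and (\ref{fQb}), the first term satisfies (\ref{unif}), and
\begin{equation}\label{b1}
|\Delta_k(z)|\le Cn(1+|z|)e^{|\Re z|/2}\ln Q_k,\qquad|\Im z|\le y_1.
\end{equation}
On the real axis, $|\Delta_k(z)|\le Cne^{C|z|}Q_k^{-1/25}$ by (\ref{dQ}). For real $x$, apply the
three lines theorem to $e^{-(z-x)^2}\Delta_k(z)$ in the strips $0\le\pm\Im z\le y_1$, and evaluate
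at $\Re z=x$. This gives
\begin{equation}\label{b2}
|\Delta_k(z)|\le Cne^{C|\Re z|}Q_k^{-c},\qquad|\Im z|\le y_0.
\end{equation}
Take a geometric mean of (\ref{b1}) and (\ref{b2}), with a sufficiently small weight on
(\ref{b2}). We obtain $|\Delta_k(z)|\le Cne^{\sigma|\Re z|}Q_k^{-c'}$ for some $c'>0$. Summation
over $k$ proves (\ref{unif}).

The analytic functions $R(z\chi)/n$ are therefore locally bounded in the strip. Cauchy's formula
gives $C_k(N)=O(n)$ for $k\ge3$. By Vitali's theorem, their convergence for real $z$ implies
locally uniform convergence in the strip. Thus (a) implies (b). For a locally bounded family,
locally uniform convergence is equivalent to convergence of all Taylor coefficients at $0$. The
product formula for $G$ gives
\[
\cG(z)=\sum_{k\ge2}(-1)^{k+1}\frac{\zeta(2k-1)}k\Big(\frac z{2\pi}\Big)^{2k},\qquad|z|<2\pi,
\]
so (b) and (c) are equivalent.

\subsection{Necessity of nonresonance.}\label{nec}
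Suppose that (b) holds and (\ref{NR}) fails. Along a subsequence, there are then $\delta_h\to0$
and $c_0>0$ with $\Sigma_h(\chi,\delta_h)\ge c_0$. Put $e_j=(E_j-\mu_h)/h$. By (F2), we may assume
that the counting measures of the points $e_j$, divided by $n$, converge vaguely. Increase
$\delta_h$, keeping $\delta_h\to0$, so that $[-\delta_h,\delta_h]$ captures the mass of the
limiting measure at $0$. Then
\begin{equation}\label{gap}
\lim_{\delta\to0}\limsup_{h\to0}\frac1n\#\{j:\delta_h<|e_j|\le\delta\}=0.
\end{equation}
Hence the Fermi level $\mu_h'=\mu_h+\delta_hh$ is nonresonant, and (\ref{asD}) holds for it too.
Let $N'$ be the corresponding number of particles in $\Lambda$.

The two states differ by the levels $j\in J=\{j:0<e_j\le\delta_h\}$, and $\#J\le Cn$. For real
$z$, adding one level multiplies $D_h(z\chi)$ by a Schur complement lying in
$[e^{-|z|},e^{|z|}]$, and changes the mean by at most $1$. Subtracting the two formulae
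(\ref{asD}), we find
\[
z^2\limsup_{h\to0}\frac1n|\Var N'-\Var N|\le C|z|.
\]
As $z$ is arbitrary, $\Var N'-\Var N=o(n)$. On the other hand,
\begin{equation}\label{dvar}
\Var N'-\Var N=-n\Sigma_h(\chi,\delta_h)+\Xi(\chi),\qquad
\Xi(f)=\sum_{j\in J}\sum_{|e_k|>\delta_h}\sgn(e_k)|f_{jk}|^2.
\end{equation}
We obtain a contradiction once we show that $\Xi(\chi)=o(n)$.

Fix $\ep\le r_0$ and let $u=a_\ep$. By (\ref{HS}) and the Cauchy--Schwarz inequality,
$|\Xi(\chi)-\Xi(u)|\le Cn\ep^{1/2}$. Let $w=w_T(u)$ with $T$ fixed. From (\ref{wjk}), (\ref{w1})
and $[w,w^*]=[w,u]$,
\[
\sum_{j\in J}\sum_k\frac2\pi\Si(T\nu_{kj})|u_{jk}|^2=\sum_{j\in J}[w,w^*]_{jj}=O(nh).
\]
Compare this sum with $\Xi(u)$, using $\sum_k|u_{jk}|^2\le1$. The terms with $|e_k|\le\delta_h$
contribute $O(T\delta_hn)$. In either sum, the terms with $\delta_h<|e_k|\le\delta$ contribute at
most $C$ times the number of such $k$, which is controlled by (\ref{gap}). In the remaining
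terms, $\frac2\pi\Si(T\nu_{kj})=\sgn(e_k)+O(1/\delta T)$. Letting $h\to0$, $T\to\infty$,
$\delta\to0$, $\ep\to0$, in this order, gives $\Xi(\chi)=o(n)$. Thus (b) implies (a), and
Theorem \ref{main} is proved.

\subsection{Extension to the entropy.}\label{ent}
Eigenvalues $t_i$ equal to $0$ or $1$ contribute neither to $S_q$ nor to
$\mathcal L(z)=\ln D_h(z\chi)-z\E N$. Write the others as $t_i=1/(1+e^{s_i})$. Since
$D_h(z\chi)=\prod_i(1-t_i+t_ie^z)$,
\[
S_q=\sum_iF_q(s_i),\qquad \mathcal L'(z)=\sum_i\Big(\frac1{1+e^{s_i-z}}-t_i\Big).
\]
For small $y>0$, the function $F_q$ is analytic in $|\Im s|\le y$ and is
$O((1+|s|)e^{-\min(1,q)|\Re s|})$ there. The function $1/(1-e^{s_i-s})$ has residue $1$ at
$s=s_i$. Consequently,
\begin{equation}\label{cont}
S_q=\frac1{2\pi i}\int_{\R-iy}F_q(s)\mathcal L'(s+i\pi)ds
-\frac1{2\pi i}\int_{\R+iy}F_q(s)\mathcal L'(s-i\pi)ds.
\end{equation}
Only values of $\mathcal L'$ on the lines $|\Im z|=\pi-y$ occur here.

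Substitute $\mathcal L(z)=\frac12z^2\Var N+R(z\chi)$. The first term contributes
\[
\Var N\int_\R F_q(s)ds=\frac{\pi^2}6\Big(1+\frac1q\Big)\Var N.
\]
For the second, use (\ref{unif}) with $1/2<\sigma<\min(1,q)$, together with Cauchy's estimate for
the derivative. Its contribution is $O(n)$. Under (\ref{NR}), dominated convergence shows that
this contribution, divided by $n$, tends to $A$ times the right-hand side of (\ref{cont}) with
$\cG$ in place of $\mathcal L$.

The function $\cG$ is analytic for $|\Im z|<2\pi$. With $\beta=z/2\pi i$,
\[
\cG'(z)=\frac\beta{2\pi i}\Big(\frac{\Gamma'}\Gamma(1+\beta)+\frac{\Gamma'}\Gamma(1-\beta)
+2\gamma_E\Big).
\]
We can therefore move both contours to the real axis. The relation $\Gamma(1+x)=x\Gamma(x)$ gives,
for real $s$,
\[
\cG'(s+i\pi)-\cG'(s-i\pi)
=\frac1{\pi i}\Big[\Re\frac{\Gamma'}\Gamma\Big(\frac12+\frac{is}{2\pi}\Big)+1+\gamma_E\Big].
\]
The limit is thus $Ac_q$, which proves Theorem \ref{entropy}.

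\section{Appendix. The nonresonance condition}
Here we prove Proposition \ref{cases}. Note that $n\Sigma_h(\chi,\delta)$ is at most the number of
eigenvalues in $(\mu_h,\mu_h+\delta h]$. It vanishes if distinct eigenvalues near $\mu$ are more
than $2\delta h$ apart.

(i) Under this hypothesis the two-term Weyl law holds \cite{PR}, \cite[Ch.~11]{DS}: for each real
$t$,
\[
\#\{j:E_j\le\mu+th\}=(2\pi h)^{-d}\,\mathrm{vol}\{|\xi|^2+V\le\mu+th\}+o(n).
\]
By monotonicity it is uniform for bounded $t$. Hence $\Sigma_h(\chi,\delta)\le C\delta+o(1)$.

(ii) By the Bohr--Sommerfeld rule for a single well at a noncritical energy \cite{HR}, the
eigenvalues near $\mu$ are at least $ch$ apart.

(iii) In suitable coordinates $V=\sum\varpi_i^2x_i^2$, and the eigenvalues are
$h\sum\varpi_i(2k_i+1)$. If all ratios $\varpi_i/\varpi_j$ are rational, distinct eigenvalues are
at least $ch$ apart. Otherwise one of two incommensurable modes is at rest on every periodic
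orbit, and (i) applies.

(iv) Put $U(r)=r^2(\mu-V(r))$. If $V$ is convex, $U'(r)/r$ is nonincreasing, so the hypothesis
holds. Let $\mathbf L=-h^2\Delta_{S^{d-1}}$, an operator with principal symbol $|x\wedge\xi|^2$.
Choose the $\psi_j$ to be products of radial functions and orthonormal spherical harmonics, with
$\mathbf L\psi_j=L_j^2\psi_j$. Then $\chi_{jk}=0$ unless $\psi_j$ and $\psi_k$ have the same
harmonic. For a given harmonic, $H$ reduces to
\[
-h^2\partial_r^2+(L^2+O(h^2))r^{-2}+V(r).
\]
The allowed region at energy $\mu$ is $\{U\ge L^2\}$, and this energy is noncritical when $L^2$ is
a regular value of $U$. Thus the Bohr--Sommerfeld rule gives a spacing of at least $ch$ near
$\mu$, uniformly for $L^2$ in a compact set of positive regular values.

The nonnegative critical values of $U$, together with $0$, form a compact null set by Sard's
theorem. The image of $\mathfrak m$ under $|x\wedge\xi|^2$ is absolutely continuous. So we can
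choose a continuous $\phi$ with values in $[0,1]$, equal to $1$ near this set, for which
$\int\phi(|x\wedge\xi|^2)^2d\mathfrak m$ is arbitrarily small.

For $g_0\in C_c^\infty$, the symbol of $g_0(H)$ decays rapidly \cite[Ch.~8]{DS}. Hence any
polynomial in $\mathbf L$ multiplied by $g_0(H)$ belongs to $\Psi$. In particular, the $L_j$ with
$E_j\le\mu+1$ are bounded. For small $\delta$, only harmonics with $\phi(L_j^2)=1$ therefore
contribute to $\Sigma_h(\chi,\delta)$. Approximating $\phi$ by polynomials and using (F2), we find
\[
\limsup_{h\to0}\Sigma_h(\chi,\delta)\le\limsup_{h\to0}\frac1n\sum_{|E_j-\mu|\le Ch}\phi(L_j^2)^2
\le C\int\phi(|x\wedge\xi|^2)^2d\mathfrak m.
\]
This proves (\ref{NR}).

(v) The set $I=\{r>0:U(r)>0\}$ is an interval containing finitely many critical points of $U$. If
there is only one, (iv) applies. Suppose that there are several. An orbit with angular momentum
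$L>0$, where $L^2$ is a regular value, oscillates in a component of $\{U>L^2\}$. It can be
periodic only if the angle
\[
\Theta(L)=\int\frac{L\,dr}{r\sqrt{U(r)-L^2}},
\]
taken over this component, is a rational multiple of $\pi$.

Continue the component in $L$ in both directions, as long as the only zeros of $U-L^2$ in its
closure are two simple ones. The function $\Theta$ is analytic on the resulting interval of $L$.
If the component shrank to a point at one end and $L$ reached $0$ at the other, $U$ would have a
single critical point in $I$. So at one of the ends $L>0$, and the limiting closed interval has
positive length and contains a multiple zero of $U-L^2$. At this end $\Theta\to\infty$ by Fatou's
lemma. Hence $\Theta$ is not constant, and periodic orbits occur for only countably many $L$. They
have $\mathfrak m$-measure zero, and (i) applies.

\end{document}
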